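# Quantile shares are universally feasible

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babichenko, Feldman, Holzman and Narayan asked whether there is a constant $c>0$ with the following property: for any $n$ agents with monotone valuations, indivisible goods can be divided so that each agent gets at least the $c$-quantile of her value in a uniformly random allocation. A positive answer was known only under the rainbow Erdős matching conjecture. We prove it unconditionally, with $c=1/5$ for every $n$. For all sufficiently large $n$ we determine the optimal level exactly: it is $(1-1/n)^{n-1}$. As a consequence, for large $n$ we obtain the product-measure form of the rainbow Erdős matching conjecture at every bias up to $1/n$.

## 1. Introduction

There are $n\ge2$ agents and a set $[m]$ of indivisible goods. Agent $i$ has a monotone valuation $v_i:2^{[m]}\to\mathbb R_{\ge0}$. Let $\mu_t$ be the law of a random set $S\subseteq[m]$ that contains each good independently with probability $t$. Throughout,
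$$p=1/n,\qquad q=1-p,\qquad \mu=\mu_p .$$
The *$c$-quantile share* of agent $i$ is
$$\tau_c(v_i)=\min\{z:\mu(v_i(S)\le z)\ge c\}.$$
The level $c$ is *feasible for $n$ agents* if, for every $m$ and all monotone valuations, some allocation gives each agent $i$ value at least $\tau_c(v_i)$. Let $c_n$ be the supremum of the feasible levels.

Babichenko, Feldman, Holzman and Narayan [BFHN] introduced these shares. Their main question was whether $\inf_n c_n>0$.

### Previous results

- [BFHN] proved $1/n\le c_n\le(1-1/n)^{n-1}$. The lower bound is a union bound, and the upper bound comes from $n-1$ identical goods. They obtained constant levels for additive, unit-demand and matroid-rank valuations.
- Assuming the rainbow Erdős matching conjecture, [BFHN] proved $c_n\ge1/(2e)$. Under the same conjecture, Jain, Mizgerd and Ravichandran [JMR] improved this to $1/e$.
- Unconditionally, [JMR] proved feasibility of a weaker, *thinned* share: the $e^{-a}$-quantile under $\mu_{a/n}$. They obtain $a=1/250$ for all $n$, and $a=1/10$ for large $n$.

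To my knowledge, no unconditional constant lower bound on $c_n$ was known, even for identical monotone valuations.

### New results

A *rainbow matching* for $\mathcal F_1,\dots,\mathcal F_n\subseteq2^{[m]}$ is a choice of pairwise disjoint sets $S_i\in\mathcal F_i$. An *up-set* is a family closed under taking supersets.

**Theorem 1.** For every $n\ge2$, any up-sets $\mathcal F_1,\dots,\mathcal F_n$ with $\mu(\mathcal F_i)>4/5$ have a rainbow matching. Hence the $1/5$-quantile share is always feasible.

**Theorem 2.** There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and all $m$, any up-sets $\mathcal F_1,\dots,\mathcal F_n$ with $\mu(\mathcal F_i)>1-q^{n-1}$ have a rainbow matching. Hence
$$c_n=(1-1/n)^{n-1}\qquad(n\ge n_0).$$

To deduce the statements about shares, take $\mathcal F_i=\{S:v_i(S)\ge\tau_c(v_i)\}$. This is an up-set with $\mu(\mathcal F_i)>1-c$. Goods left over by a rainbow matching can be assigned arbitrarily.

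**Corollary 3.** Let $n\ge n_0$, and let $\mathcal F_1,\dots,\mathcal F_n\subseteq 2^{[m]}$ have no rainbow matching.

(a) For every $0<t\le1/n$, we have $\min_i\mu_t(\mathcal F_i)\le1-(1-t)^{n-1}$.

(b) If the families are $k$-uniform, $k>8$ and $m\ge n(k+k^{2/3})$, then
$$\min_i|\mathcal F_i|\le\frac{1+k^{-1/3}}{1-2k^{-1/3}}\left[\binom mk-\binom{m-n+1}k\right].$$

Part (a) is tight for the family of sets meeting $[n-1]$. It also extends the thinned result of [JMR] to every $a\le1$ when $n\ge n_0$.

In the range of (b), the rainbow Erdős matching conjecture [AH, HLS] predicts the bound without the prefactor. For large $n$ and unrestricted $k$, that exact bound is known for $m>3enk$ [K], and for $m\ge\frac53nk$ when the families coincide [FK]. These results give (a) up to biases of about $1/(3en)$ and $3/(5n)$ respectively. The recent single-family results [CLZ, CSW] need $n$ to be large in terms of $k$, so they do not cover the regime $k\to\infty$ that arises for quantile shares.

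The constant $n_0$ is very large. The exact value of $c_n$ for $3\le n<n_0$ remains open.

### Method and credit

Our method resembles an idea of Fleischer and Lyu [FL] for buying private data. They offer everyone one contract whose terms depend on a hidden type. The terms are set at a common quantile of each type's cost distribution, so all types accept with the same probability. The mechanism can then work with acceptance probabilities instead of values.

Our setting is dynamic. Quantile shares initially give all agents a common bound on their rejection probabilities. As goods are allocated, these probabilities drift apart. For each good we therefore offer one contingent contract, written on a common quantile scale and valid for every valuation. Section 2 constructs this contract and proves Theorem 1. The resulting auction is also related to Richman and poorman bidding games [LLPSU], their use in fair division [MKT, BEF], and the Borell–Ehrhard game [vH].

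For Theorem 2, a second scale handles instances close to the extremal example without any loss. All other instances are handled by a rounding theorem that is independent of $m$ (Section 3) and a stable small-deviation inequality (Section 4). The latter refines the way Feige's conjecture was deduced in [FHWYZZ, NW] from a theorem of Vlassis and Thomas [VT]. The link between fractional matchings and small deviations comes from [AFHRRS].

## 2. A contingent contract

For a price $\Delta\ge0$, define
$$\kappa=\begin{cases}\Delta,& q\Delta\ge1\quad(\text{a large price}),\\[2pt] \frac89(q\Delta)^2,& q\Delta<1\quad(\text{a small price}).\end{cases}$$
For a budget $y\in[0,n)$, put
$$\zeta=p\kappa(y-1),\qquad u=y+\zeta+p\Delta,\qquad v=u-\Delta .$$
The contract says that the budget becomes $v$ if the agent receives the good, and $u$ otherwise.

Since $0\le\kappa\le\Delta$, we have $v\le y\le u$. For a large price, $u=y(1+p\Delta)\ge y/q$. We will also use the identities
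$$q(u-y)-p(y-v)=\zeta,\qquad q(u-y)^2+p(y-v)^2=\zeta^2+pq\Delta^2. \tag{1}$$

A *scale* is a continuous function $G$ on $\mathbb R$ that vanishes on $(-\infty,0]$, is strictly increasing on $[0,\infty)$, has $G(n)=1$, and satisfies
$$qG(u)+pG(v)\ge G(y)\qquad\text{for all }y\in[0,n),\ \Delta\ge0. \tag{2}$$
Its quantile function is $\psi=G^{-1}:[0,1]\to[0,n]$.

**Lemma 4.** Let $G$ be a scale. If up-sets $\mathcal F_1,\dots,\mathcal F_n$ satisfy $\sum_i\psi(1-\mu(\mathcal F_i))<n$, then they have a rainbow matching.

*Proof.* Allocate the goods one at a time. The *rejection probability* $x_i$ is the probability that agent $i$'s current bundle, together with a $p$-random subset of the unallocated goods, lies outside $\mathcal F_i$. Put $y_i=\psi(x_i)$. We maintain the invariant $\sum_i y_i<n$.

Let $b_i$ be the new rejection probability if $i$ receives the next good, and $a_i$ the new rejection probability if she does not. Then $b_i\le a_i$ and $x_i=qa_i+pb_i$. Give the good to an agent attaining
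$$\Delta=\max_i\big(\psi(a_i)-\psi(b_i)\big).$$

Let $u_i$ be the value of $u$ for budget $y_i$ and price $\Delta$. We claim that $\psi(a_i)\le u_i$. Otherwise $\psi(b_i)>u_i-\Delta$ as well, and (2) gives the contradiction
$$x_i>qG(u_i)+pG(u_i-\Delta)\ge G(y_i)=x_i .$$
The new total budget is therefore
$$\sum_i\psi(a_i)-\Delta\le\sum_iu_i-\Delta=n+(1+p\kappa)\Big(\sum_iy_i-n\Big)<n .$$
At the end, each $x_i$ is $0$ or $1$. Since $\psi(1)=n$, all of them are $0$. ∎

### 2.1 Proof of Theorem 1

Let $y_*=(1-1/\sqrt5)^{-1}$. Then $1.8<y_*<1.81$ and $0.305<y_*^{-2}<0.306$. Define $G_0(t)=0$ for $t\le0$, and
$$G_0(t)=\begin{cases}(t+t^2)/10,&0\le t\le1,\\ 1/5+(t-1)/y_*^2,&1\le t\le y_*,\\ 1-1/t,&t\ge y_*.\end{cases}$$
The middle piece is tangent to $1-1/t$ at $y_*$. So $G_0$ is convex on $(-\infty,y_*]$ and concave on $[1,\infty)$, and $G_0(t)\ge1-1/t$ for all $t>0$.

**Lemma 5.** For $n\ge6$, the function $G_0$ satisfies (2).

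*Proof.* First we show:
$$\text{if }y\le y_*\text{ and }u\ge y/q,\text{ then (2) holds.} \tag{3}$$
The ratio $G_0(t)/t$ is nondecreasing on $(0,y_*]$. On $[y_*,\sqrt5]$ it equals $t^{-1}(1-t^{-1})$, which is at least its value at $y_*$. Since $y/q\le1.2y_*<\sqrt5$, we get $qG_0(y/q)\ge G_0(y)$. This proves (3).

*Case 1: large price.* If $y\le y_*$, use (3). If $y>y_*$, then $G_0(u)-G_0(y)=p\Delta/u=p(1-v/u)$. So (2) is equivalent to $G_0(v)\ge(v-1)/u$. This is trivial for $v\le1$. For $v>1$ it follows from $G_0(v)\ge(v-1)/v$.

*Case 2: small price and $y\le1$.* Suppose first that $v<-1$. Then $1+y<\Delta<1/q$, so $y<p/q\le q$. Using $\kappa\le q\Delta$, we get
$$u-y\ge p\Delta(p+qy)\ge p(1+y)(p+qy)\ge p(p+y)\ge py/q,$$
and (3) applies.

Now suppose $v\ge-1$. Let $H(t)=(t+t^2)/10$ for $t\le1$, and continue $H$ along its tangent for $t>1$. Then $H$ is convex, and $H\le G_0$ on $[-1,y_*]$. This interval contains $u$ and $v$.

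Put $z=qu+pv=y+\zeta\le y$. Bound $H(u)$ by the tangent at $z$, and expand $H(v)$ exactly around $z$. This gives
$$qH(u)+pH(v)\ge H(z)+p(q\Delta)^2/10 .$$
Since $(1+2y)(1-y)\le9/8$, convexity also gives
$$H(y)-H(z)\le p\kappa(1+2y)(1-y)/10\le p(q\Delta)^2/10 .$$
As $H(y)=G_0(y)$, inequality (2) follows.

*Case 3: small price and $y>1$.* Let $\hat G$ agree with $G_0$ on $[1,\infty)$ and continue the linear piece to the left. Then $\hat G\le G_0$ and $\hat G'(t)=\max(t,y_*)^{-2}$. Put $\hat y=\max(y,y_*)$. By (1),
$$\hat y^2\big[q\hat G(u)+p\hat G(v)-\hat G(y)\big]=\zeta-qI_1-pI_2,$$
where
$$I_1=\int_y^u(1-\hat y^2\hat G'(t))\,dt,\qquad I_2=\int_v^y(\hat y^2\hat G'(t)-1)\,dt .$$
It suffices to show that $qI_1+pI_2\le\zeta$.

Suppose $y\le y_*$. Then $I_2=0$, and $I_1=0$ unless $u>y_*$. Assume $u>y_*$ and write $s=q\Delta<1$. We have
$$u-y\le ps\big(1.2+\tfrac89\cdot0.81\big)=1.92ps\le0.32 .$$
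Hence $y\ge1.48$ and $\zeta\ge0.42ps^2$. On the other hand,
$$I_1=(u-y_*)^2/u\le(1.92ps)^2/1.8\le0.35ps^2 .$$

Suppose instead $y>y_*$. Then $I_1=(u-y)^2/u\le(u-y)^2/y$. We also have $I_2\le(y-v)^2y/y_*^2$. Indeed, if $v\ge y_*$ then $I_2=(y-v)^2/v$. Otherwise, with $a=y-y_*$ and $b=y_*-v$,
$$I_2=a^2/y_*+b(y^2/y_*^2-1)\le(a^2+2ab)\,y/y_*^2 .$$
Using (1) and $(y-v)^2\le q\Delta^2$, we obtain
$$qI_1+pI_2\le\frac{\zeta^2+pq\Delta^2}{y}+p(y-v)^2\Big(\frac y{y_*^2}-\frac1y\Big)\le\frac{\zeta^2}y+\frac{pq\Delta^2y}{y_*^2}.$$
Finally, put $\omega=1-1/y\in[1/\sqrt5,1]$. Then
$$\zeta-\frac{\zeta^2}y=p\kappa\omega y(1-p\kappa\omega)\ge pq\Delta^2y\cdot\frac{20}{27}\,\omega\Big(1-\frac{4\omega}{27}\Big)\ge0.309\,pq\Delta^2y .$$
Since $y_*^{-2}<0.306$, this completes the proof. ∎

*Proof of Theorem 1.* For $n\le5$, apply the union bound to a uniformly random allocation. For $n\ge6$, the function $G_0/q$ is a scale, and its value at $1$ exceeds $1/5$. Every initial budget is therefore below $1$, and Lemma 4 applies. ∎

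### 2.2 Instances close to the extremal example

**Lemma 6.** For $n\ge400$ there is a scale $G$ with $G(t)=q^{n/t-1}$ for $t\ge21$, and $\psi(x)\le11x$ for $x\le1/11$.

*Proof.* Let $\Lambda=-n\log q\in[1,20/19]$. Set $G=\lambda G_0$ on $(-\infty,20]$, and write $\rho(t)=t^2G'(t)/G(t)$. On $[y_*,20]$ we have $\rho(t)=t/(t-1)$.

Extend $G$ by letting $\rho$ decrease linearly from $20/19$ to $\Lambda$ on $[20,21]$, and equal $\Lambda$ afterwards. Choose $\lambda$ so that $G(n)=1$. This gives the stated formula for $t\ge21$. Also $G(20)\ge e^{-1/19}$, so $\lambda\ge0.99$. Thus $G(t)\ge t/11$ on $[0,1]$, which gives the bound on $\psi$.

It remains to check (2). Let $y\le19$. If $u\le20$, use Lemma 5. If $u>20$, use $G(19)/G(20)=360/361\le q$.

Next let $y>19$ and let the price be large. Since $\rho\ge\Lambda$ on $[19,\infty)$,
$$G(y)/G(u)\le e^{-\Lambda(1/y-1/u)}=q^{\Delta/u}.$$
If $v\le0$, this is at most $q$, and we are done. If $v>0$, convexity gives $q^{\Delta/u}\le q+pv/u$, so it suffices to show $G(v)/v\ge G(u)/u$. This holds because $G(t)/t$ is nonincreasing on $[2,\infty)$, while on $(0,2]$ it is at least $\lambda/10>G(19)/19$.

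Finally let $y>19$ and let the price be small. Then $v\ge y-1$. On $[18,\infty)$, the derivative $G'$ is continuous and piecewise smooth, with
$$(\log G')'=\rho/t^2+\rho'/\rho-2/t\ge-1/19-1/9>-1/5 .$$
So $G'(t)/G'(y)\ge1-(t-y)/4$ on $[y,u]$, and $G'(t)/G'(y)\le1+(y-t)/4$ on $[v,y]$. Integrating and using (1),
$$qG(u)+pG(v)-G(y)\ge G'(y)\big[\zeta-(\zeta^2+pq\Delta^2)/8\big].$$
This is nonnegative, because $pq\Delta^2\le16pq^2\Delta^2\le\zeta\le1$. ∎

**Proposition 7.** Let $n\ge400$ and $\beta=1/200$. Let $\mathcal F_1,\dots,\mathcal F_n$ be up-sets with $\mu(\mathcal F_i)>1-q^{n-1}$. Suppose some set $J$ of $n$ goods satisfies
$$\sum_{i=1}^n\sum_{j\in J}b_{ij}\le\beta^3n^2,\qquad\text{where } b_{ij}=\mu\big(S\notin\mathcal F_i\mid S\cap J=\{j\}\big). \tag{4}$$
Then there is a rainbow matching.

*Proof.* Call $j\in J$ *useful* if fewer than $\beta n$ agents have $b_{ij}>\beta$. By (4), at most $\beta n$ goods of $J$ are not useful. Put $r=\lceil\beta n\rceil$. We allocate $n-r$ useful goods, one at a time, to distinct agents. Call an agent *waiting* if she has not yet received a good.

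At step $t$, give the current good $j$ to the waiting agent whose rejection probability after receiving it is smallest. Call that probability $\beta_t$. By monotonicity, waiting agent $i$ would have rejection probability at most $b_{ij}$ after receiving $j$. More than $\beta n$ agents are waiting, so $\beta_t\le\beta$.

For every other waiting agent, the rejection probability changes from $x$ to at most
$$(x-p\beta_t)/q\le xe^{-p\beta_t}/q\le x\,q^{\beta_t/2-1}.$$
Put $B=\sum_t\beta_t\le\beta n$. After all $n-r$ steps, each of the $r$ waiting agents has rejection probability below $q^{r+B/2-1}$. Each step multiplies any rejection probability by at most $1/q$. So the recipient at step $t$ ends with rejection probability at most $\beta_tq^{-(n-1)}\le3\beta_t$.

Use the scale of Lemma 6. Since $r+B/2\le n/100$, the total budget is less than
$$\frac{rn}{r+B/2}+33B=n-\frac B2\cdot\frac n{r+B/2}+33B\le n .$$
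Now apply Lemma 4 to the remaining goods. ∎

## 3. A rounding theorem independent of the number of goods

For a price vector $w\in[0,\infty)^m$, write
$$w(S)=\sum_{j\in S}w_j,\qquad Y_w(S)=w(S)-p\,w([m]).$$

**Theorem 8.** For every $\delta\in(0,1]$ there is $n_1(\delta)$ such that the following holds for all $n\ge n_1(\delta)$ and all $m$. Suppose that for every $w\in[0,\infty)^m$ there are reals $t_1,\dots,t_n$ with
$$\sum_it_i\le0\qquad\text{and}\qquad\mu\big(\mathcal F_i\cap\{Y_w\le t_i\}\big)\ge\delta\quad\text{for all }i. \tag{5}$$
Then $\mathcal F_1,\dots,\mathcal F_n$ have a rainbow matching.

*Proof.* Put $K=16/\delta^2$. For a function $f$ on $2^{[m]}$, let $f_t=\mathbb E_\mu[f\mid S\cap[t]]$. Call a probability density $f$ with respect to $\mu$ *regular* if
$$f(S)^2\le Kf_t(S)\qquad\text{for all }S\text{ and all }0\le t\le m .$$
The regular densities supported in a given family form a compact convex set.

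**Step 1: every event $A$ with $\mu(A)\ge\delta$ supports a regular density.**

Let $h_t=\mu(A\mid S\cap[t])$, let $M_t=\min_{s\le t}h_s$, and let $M=M_m$. Then $M$ vanishes outside $A$.

Condition on $S\cap[t]$. By optional stopping, the martingale $h$ stays at least $M_t/2$ from then on with probability at least $h_t-M_t/2\ge M_t/2$. Hence
$$\mathbb E_\mu[M\mid S\cap[t]]\ge M_t^2/4\ge M^2/4 .$$
In particular $\mathbb E_\mu M\ge\delta^2/4$. So $M/\mathbb E_\mu M$ is regular.

**Step 2: a fractional allocation.** We claim that there are laws $\nu_i$ on $\mathcal F_i$, with regular densities, such that
$$\sum_i\nu_i(j\in S)\le1\qquad\text{for every }j. \tag{6}$$
The achievable vectors of left-hand sides form a nonempty compact convex set. If none satisfies (6), separation gives $w\ge0$ such that $\sum_i\mathbb E_{\nu_i}w(S)>w([m])$ for every choice of such laws. Applying Step 1 to the events in (5) contradicts this.

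**Step 3: a variance bound for one agent.** Let $\nu$ have a regular density $f$, and put $r_j=\nu(j\in S\mid S\cap[j-1])$.

Fix a history $S\cap[j-1]$ with $\phi:=f_{j-1}>0$, and let $\phi^+$ be the value of $f_j$ when $j\in S$. By regularity, both $\phi$ and $\phi^+$ are at most $\sqrt{K\phi}$. Thus
$$r_j=p\phi^+/\phi\le p\sqrt{K/\phi}. \tag{7}$$
Conditionally on the same history,
$$\sqrt\phi-\mathbb E_\mu\sqrt{f_j}=\frac{\mathbb E_\mu(\sqrt{f_j}-\sqrt\phi)^2}{2\sqrt\phi}\ge\frac{p(\phi^+-\phi)^2}{8\sqrt K\,\phi}=\frac{\phi\,(r_j-p)^2}{8\sqrt K\,p}.$$
Average over histories under $\mu$ and sum over $j$. The left side telescopes to at most $1$, so
$$\mathbb E_\nu\sum_j(r_j-p)^2\le8\sqrt K\,p .$$

For $l>t$, define the *forecast* $g_t(l)=\nu(l\in S\mid S\cap[t])$. For $l>j$ we can write
$$g_j(l)-g_{j-1}(l)=(\mathbf 1_{j\in S}-r_j)\,d_j(l),$$
where the vector $d_j=(d_j(l))_{l>j}$ depends only on $S\cap[j-1]$. Take $d_j=0$ if $r_j\in\{0,1\}$. Since $g_{l-1}(l)=r_l$, orthogonality of martingale increments gives
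$$\mathbb E_\nu\sum_jr_j(1-r_j)\|d_j\|^2=\sum_l\operatorname{Var}_\nu(r_l)\le8\sqrt K\,p. \tag{8}$$
All norms are Euclidean.

**Step 4: the allocation process.** Process the goods in order. Evaluate agent $i$'s quantities $f^i_t,r^i_j,g^i_t,d^i_j$ at the bundle she has actually received so far.

Before step $j$, put $\varepsilon_j=(\sum_ir_j^i-1)_+$, and set $\varepsilon_{m+1}=0$. Stop before step $j$ if any of the following holds:

1. $j=m+1$;
2. $f^i_{j-1}<n^{-3/2}$ for some $i$;
3. $\sum_{l\le j}\varepsilon_l^2>n^{1/8}$.

Otherwise let $\eta_j=\varepsilon_j/(1+\varepsilon_j)$. Give good $j$ to agent $i$ with probability $(1-\eta_j)r_j^i$, and to nobody with the remaining probability.

Let $\tau$ be the number of steps performed. By (7), at every performed step,
$$r_j^i\le\sqrt K\,n^{-1/4}\le1/3$$
for large $n$. In particular each agent's history always has positive $\nu_i$-probability, so everything is well defined. If $\tau=m$, the bundles form a rainbow matching. We show that this happens with positive probability.

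**Step 5: each agent nearly follows her own law.** Define a likelihood ratio $L^i_t$ with $L_0^i=1$. At a performed step $j$, write $r=r^i_j$, $\eta=\eta_j$ and $z=\eta r/(1-r)$. Divide $L^i$ by $1-\eta$ if $i$ receives the good, and by $1+z$ otherwise. The actual probabilities of these two outcomes are $r(1-\eta)$ and $(1-r)(1+z)$.

So multiplying a $\nu_i$-martingale by $L^i_t$ gives a martingale for the process. Let $\Phi_t\ge0$ be any function of agent $i$'s history up to time $t$. Applying this observation to the martingale $\mathbb E_{\nu_i}[\max_s\Phi_s\mid S\cap[t]]\ge\Phi_t$ gives
$$\mathbb E[L^i_\tau\Phi_\tau]\le\mathbb E_{\nu_i}\max_t\Phi_t. \tag{9}$$

Let $N=\lceil2\log_2n\rceil+1$. For large $n$ we have $Nz\le1$. One step multiplies $(L^i)^{1-N}$, in conditional expectation, by
$$r(1-\eta)^N+(1-r)(1+z)^N\le1+N^2\eta^2r .$$
Here we used $(1-\eta)^N\le1-N\eta+N^2\eta^2/2$ and $(1+z)^N\le1+Nz+N^2z^2$.

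Stopping rule 3 ensures $\sum_{j\le\tau}\eta_j^2\le n^{1/8}$. Therefore, for large $n$,
$$\mathbb E\,(L^i_\tau)^{1-N}\le\exp\big(N^2\sqrt K\,n^{-1/8}\big)\le2 .$$
By Markov's inequality and a union bound, the event $\mathcal E=\{L^i_\tau\ge1/2\text{ for all }i\}$ has probability at least $1-2/n$.

Stopping at the first time that $f^i_t<n^{-3/2}$ shows that $\nu_i(\min_tf^i_t<n^{-3/2})\le n^{-3/2}$. So (9) gives
$$\Pr\big(\mathcal E\text{ holds and }f^i_\tau<n^{-3/2}\text{ for some }i\big)\le2n^{-1/2}. \tag{10}$$
Put $Q_j=\sum_ir^i_j\|d^i_j\|^2$. By (8), (9) and $1-r^i_j\ge1/2$, we have $\mathbb E[\mathbf 1_{\mathcal E}\sum_{j\le\tau}Q_j]\le32\sqrt K$. Hence
$$\Pr\Big(\mathcal E\text{ holds and }\sum_{j\le\tau}Q_j>128\sqrt K\Big)\le1/4. \tag{11}$$

**Step 6: the excess demand stays bounded.** Define a vector $e_t$ by
$$e_t(l)=\sum_i\big(g^i_t(l)-g^i_0(l)\big),\qquad l>t .$$
Then $e_0=0$, and (6) gives $\varepsilon_j\le|e_{j-1}(j)|$.

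Condition on the past before a performed step $j$. Let $e'$ be $e_{j-1}$ with coordinate $j$ deleted, so that $\|e'\|^2+\varepsilon_j^2\le\|e_{j-1}\|^2$. If $\xi_i$ indicates that agent $i$ receives good $j$, then
$$e_j=e'+\sum_i(\xi_i-r^i_j)\,d^i_j .$$
The added vector has mean $-\eta_j\sum_ir^i_jd^i_j$. By Cauchy–Schwarz, this mean has norm at most $\varepsilon_j\sqrt{Q_j}$. The total variance of the added vector is at most $Q_j$, because at most one $\xi_i$ is nonzero. Therefore
$$\mathbb E\|e_j\|^2\le\big(\|e'\|+\varepsilon_j\sqrt{Q_j}\big)^2+Q_j\le(1+2Q_j)\|e'\|^2+(\tfrac12+Q_j)\varepsilon_j^2+Q_j .$$

Set $Z_t=1+\|e_t\|^2+\frac12\sum_{j\le t}\varepsilon_j^2$. The last inequality gives $\mathbb E[Z_j\mid\text{past}]\le(1+2Q_j)Z_{j-1}$. So $Z_t\exp(-2\sum_{j\le t}Q_j)$, stopped at $\tau$, is a nonnegative supermartingale starting at $1$. Its final value exceeds $4$ with probability at most $1/4$.

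Combine this with (10) and (11). With probability at least $1/2-2/n-2n^{-1/2}>0$, rule 2 is not triggered and
$$\sum_{j\le\tau+1}\varepsilon_j^2\le2Z_\tau\le8e^{256\sqrt K}.$$
For large $n$ this is at most $n^{1/8}$, so rule 3 is not triggered either. Hence $\tau=m$. Every requirement on $n$ depended only on $K$. ∎

## 4. A stable small-deviation inequality

Let $E_0,E_1,\dots$ be independent exponential random variables of mean one. We use the following theorem, which proves a conjecture of Gaffke.

**Theorem (Vlassis–Thomas [VT, Theorem 1]).** For $x\in[0,\infty)^N$, let
$$\mathsf K(x)=\Pr\Big(\sum_{j=1}^N(x_j-1)E_j\le E_0\Big).$$
If $X_1,\dots,X_N$ are independent and nonnegative with means at most one, then $\Pr(\mathsf K(X)\le a)\le a$ for all $a\in[0,1]$.

We also use two standard facts. A nonconstant affine combination of the $E_j$ has a log-concave density and a log-concave survival function. A log-concave density on $\mathbb R$ with variance $\sigma^2$ is at most $1/\sigma$ everywhere [LV, Section 5].

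**Lemma 9.** There are absolute constants $C,\delta_0>0$ with the following property. Let $T=a_0+\sum_{j=1}^ma_jE_j$ be nonconstant, with
$$\mathbb ET\ge0\qquad\text{and}\qquad\Pr(T>0)\le1/e+\delta,$$
where $0<\delta\le\delta_0$. Let $s$ be a coefficient of largest absolute value among $a_1,\dots,a_m$. Then
$$s>0,\qquad \mathbb ET\le C\delta s,\qquad\sum_{j\ge1}a_j^2-s^2\le C\delta s^2 .$$

*Proof.* Put $b=\Pr(T>0)\in(0,1)$. The concave function $\log\Pr(T>t)$ has a supporting line at $0$ with negative slope. Rescale $T$ so that this slope is $-1$. Then $\Pr(T>t)\le\min(1,be^{-t})$ for all $t$.

We can therefore couple $T$ with a mean-one exponential $E$ so that $T\le E+\log b$. It follows that
$$0\le\mathbb ET\le1+\log b\le e\delta,\qquad\mathbb E|T-(E-1)|\le2e\delta .$$

Let $P(x)=\prod_{j\ge1}(1+a_j^2x)=1+\sum_{l\ge1}\pi_lx^l$. The characteristic function of $T$ has modulus $P(t^2)^{-1/2}$. Comparing with $E-1$ at $t=1$ and $t=2$ gives $P(1)=2+O(\delta)$ and $P(4)=5+O(\delta)$. Hence
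$$\sum_{l\ge2}(4^l-4)\pi_l=P(4)-4P(1)+3=O(\delta).$$
All $\pi_l$ are nonnegative, so $\pi_2=O(\delta)$ and $\pi_1=1+O(\delta)$. Since
$$2\pi_2=\sum_{j\ge1}a_j^2(\pi_1-a_j^2)\ge\pi_1(\pi_1-s^2),$$
we get $\pi_1-s^2=O(\delta)$ and $|s|=1+O(\delta)$.

The other terms of $T$ thus have total variance $O(\delta)$. So the laws of $s(E-1)$ and $E-1$ are within $O(\sqrt\delta)$ in $L^1$-Wasserstein distance. The laws of $1-E$ and $E-1$ differ, so $s>0$ when $\delta_0$ is small. ∎

**Proposition 10.** For every $\gamma\in(0,1]$ there are $\delta_\gamma>0$ and $n_2(\gamma)$ with the following property. Let $m\ge n\ge n_2(\gamma)$, and let $w_1\ge\dots\ge w_m\ge0$ with $w\ne0$. Put
$$\theta=p\sum_{j\le n}w_j,\qquad V=p\sum_{j>n}w_j^2 .$$
If $V\ge\gamma\theta^2$, then $\mu(Y_w\le0)\ge1/e+\delta_\gamma$.

*Proof.* Write $Y=Y_w$, and rescale so that $\max(\theta,\sqrt V)=1$. Then $\gamma\le V\le1$, and $w_j\le\theta\le1$ for $j\ge n$. Let $I=\{j:j\le(1-\gamma/4)n\}$. For $j\notin I$,
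$$w_j\le\theta/(1-\gamma/4)\le\theta+\gamma/3 .$$
Fix $\eta\in(0,1)$, sufficiently small in terms of $\gamma$ only.

**Two exceptional events.** Let
$$\mathcal B_1=\Big\{S:\sum_{j>n}w_j(\mathbf 1_{j\in S}-p)<-1/\eta\Big\}.$$
For $X\ge0$ and $\lambda\ge0$ we have $\mathbb Ee^{-\lambda X}\le\exp(-\lambda\mathbb EX+\lambda^2\mathbb EX^2/2)$. Since $V\le1$, Chernoff's method gives $\mu(\mathcal B_1)\le e^{-1/(2\eta^2)}$.

For nonempty $S$, let $S^-$ be $S$ with one heaviest element removed. Define
$$\mathcal B_2=\Big\{S:\ S\cap I=\emptyset,\ \ Y(S)>0,\ \ \sum_{j\in S^-}w_j^2<\eta^2\Big\}.$$
To bound its measure, consider
$$\mathcal B=\Big\{S:\ \sum_{j\in S}w_j^2\le2\eta^2,\ \ Y(S)>-\theta-\gamma/3\Big\}.$$
Each set in $\mathcal B_2$ either lies in $\mathcal B$, or arises from a set in $\mathcal B$ by adding one element of weight above $\eta$. There are at most $n(1+\eta^{-2})$ such elements, and adding one multiplies the measure by $p/q$. So $\mu(\mathcal B_2)\le5\eta^{-2}\mu(\mathcal B)$.

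Put $\omega_j=w_j-\min(w_j,w_j^2/\eta)$. The minimum is at least $w_j-\eta$ for $j\le n$, and at least $w_j^2$ for $j>n$. Hence
$$p\sum_j\omega_j\le p\,w([m])-\theta+\eta-\gamma .$$
The variable $W=\prod_{j\in S}(1+\omega_j/\eta)$ has mean at most $\exp(p\sum_j\omega_j/\eta)$. On $\mathcal B$,
$$\log W\ge\frac{w(S)}\eta-\frac3{2\eta^2}\sum_{j\in S}w_j^2\ge\frac{p\,w([m])-\theta-\gamma/3}\eta-3 .$$
Markov's inequality gives $\mu(\mathcal B)\le e^{4-2\gamma/(3\eta)}$. So, for small $\eta$,
$$\mu(\mathcal B_1\cup\mathcal B_2)\le\eta^6/4. \tag{12}$$

**Perturbed weights.** Put $w'_j=w_j+\eta^4\mathbf 1_{j\in I}$. For a fixed set $S$, define
$$T_S=\sum_jw'_j(\mathbf 1_{j\in S}-p)E_j,\qquad R(S)=\Pr(T_S>0).$$
Apply the Vlassis–Thomas theorem to the independent, nonnegative, mean-one variables
$$X_j=1+\frac{w'_j(\mathbf 1_{j\in S}-p)}{pw'_1},\qquad j\ge2,$$
with $E_1$ in the role of $E_0$. Then $\mathsf K(X)=1-R(S\setminus\{1\})$. The event $1\notin S$ is independent of $X$, so
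$$\mu\big(R(S)<1/e+\eta^6\big)\ge q\,(1/e+\eta^6). \tag{13}$$

We claim that every $S\notin\mathcal B_1\cup\mathcal B_2$ with $R(S)<1/e+\eta^6$ has $Y(S)\le0$. Suppose instead that $Y(S)>0$. Note that
$$\mathbb ET_S=Y(S)+\eta^4\big(|S\cap I|-p|I|\big).$$

*Case 1: $S$ meets $I$.* Then $\mathbb ET_S\ge Y(S)+\eta^4\gamma/4$. Let $M=\max_{j\in S}w_j$. Only elements of $S$ have positive coefficients in $T_S$. So Lemma 9 gives
$$\mathbb ET_S\le C\eta^6(M+1).$$
If $M\le4/\eta$, this forces $\eta^4\gamma/4\le5C\eta^5$, which is false for small $\eta$. If $M>4/\eta$, a heaviest element of $S$ lies in $[n]$. Since $S\notin\mathcal B_1$, we get $Y(S)\ge M-\theta-1/\eta\ge M/2$. This is again a contradiction for small $\eta$.

*Case 2: $S$ avoids $I$.* Then $\mathbb ET_S\ge-\eta^4$. Since $S\notin\mathcal B_2$, the squared coefficients of $T_S$ sum to at least $q^2\eta^2\ge\eta^2/4$, even after any one of them is deleted. In particular, the density of $T_S$ is at most $2/\eta$. Hence
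$$\Pr(T_S+\eta^4>0)\le1/e+3\eta^3 .$$
Apply Lemma 9 to $T_S+\eta^4$. Its coefficient $s$ is positive, so it belongs to an element of $S$, and $s\le\theta+\gamma/3\le2$. The lemma now gives $\eta^2/4\le12C\eta^3$, which is false for small $\eta$.

This proves the claim. By (12) and (13), for large $n$,
$$\mu(Y\le0)\ge q(1/e+\eta^6)-\eta^6/4\ge1/e+\eta^6/2 .$$
Take $\delta_\gamma=\eta^6/2$. ∎

## 5. Proof of Theorem 2

By adding irrelevant goods, we may assume $m\ge n$. Fix the absolute constants
$$\beta=1/200,\qquad\alpha=\beta^3/9,\qquad\gamma=\alpha^4,\qquad\delta=\min(\delta_\gamma/2,\ \alpha/20).$$
For large $n$, the hypothesis gives
$$1-\mu(\mathcal F_i)<q^{n-1}\le1/e+\delta .$$

If some set $J$ of $n$ goods satisfies (4), Proposition 7 finishes the proof. Assume that no such set exists. We verify (5) for every price vector $w$, and then Theorem 8 finishes the proof.

The case $w=0$ is trivial. Otherwise relabel the goods so that $w$ is nonincreasing, and define $\theta$ and $V$ as in Proposition 10. If $V\ge\gamma\theta^2$, that proposition gives (5) with all $t_i=0$.

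Suppose $V<\gamma\theta^2$. Rescale so that $\theta=1$, and put $J=[n]$. Then
$$Y_w=w(S\cap J)-1+U,\qquad\text{where } U=\sum_{j>n}w_j(\mathbf 1_{j\in S}-p).$$
The variable $U$ is independent of $S\cap J$. By Chebyshev's inequality, $\mu(U>\alpha)\le\alpha^2$.

The average weight on $J$ is $1$, so at least $\alpha n/2$ goods of $J$ have weight at most $1+\alpha$. Consider the outcomes in which $S\cap J$ is empty or consists of one such good. For large $n$, these give
$$\mu(Y_w\le2\alpha)\ge\big(q^n+\tfrac\alpha2q^{n-1}\big)(1-\alpha^2)\ge1/e+\alpha/10 .$$
Hence $t_i=2\alpha$ satisfies the measure condition in (5) for every agent.

Call agent $i$ *flexible* if $\mu(S\in\mathcal F_i,\ S\cap J=\emptyset)\ge\alpha$. For a flexible agent we may instead take $t_i=-1+\alpha$, because
$$\mu\big(\mathcal F_i\cap\{Y_w\le-1+\alpha\}\big)\ge\alpha-\alpha^2\ge\delta .$$
If at least $3\alpha n$ agents are flexible, then $\sum_it_i\le2\alpha n-3\alpha n(1-\alpha)\le0$, and (5) holds.

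It remains to rule out the possibility that fewer than $3\alpha n$ agents are flexible. For an agent $i$ who is not flexible,
$$pq^{n-1}\sum_{j\in J}b_{ij}\le\mu(S\notin\mathcal F_i,\ S\cap J\ne\emptyset)\le q^{n-1}-q^n+\alpha\le2\alpha$$
for large $n$. Since $q^{n-1}>1/3$, this gives $\sum_{j\in J}b_{ij}\le6\alpha n$. For a flexible agent, the same sum is at most $n$. Therefore
$$\sum_i\sum_{j\in J}b_{ij}\le6\alpha n^2+3\alpha n^2=\beta^3n^2 .$$
So $J$ satisfies (4), contrary to our assumption.

This proves that a rainbow matching exists. The upper bound $c_n\le(1-1/n)^{n-1}$ of [BFHN] then gives the exact value of $c_n$. ∎

## 6. Proof of Corollary 3

Replacing each family $\mathcal F_i$ by its upward closure $\mathcal F_i^\uparrow$ creates no rainbow matching.

(a) We use the standard inequality $\mu_{s^g}(\mathcal A)\le\mu_s(\mathcal A)^g$, valid for up-sets $\mathcal A$, $s\in(0,1)$ and $g\ge1$ [G, Theorem 2.38]. Choose $g\ge1$ with $(1-t)^g=q$. Apply the inequality to $\mathcal A=\{[m]\setminus S:S\notin\mathcal F_i^\uparrow\}$ with $s=1-t$. This gives
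$$1-\mu(\mathcal F_i^\uparrow)\le\big(1-\mu_t(\mathcal F_i^\uparrow)\big)^g .$$
If (a) failed, the right side would be below $q^{n-1}$ for every $i$. This contradicts Theorem 2.

(b) Let $t=(k+k^{2/3})/m\le1/n$ and $d_i=|\mathcal F_i|/\binom mk$. By double counting, $\mathcal F_i^\uparrow$ has density at least $d_i$ on every level from $k$ upwards. Chebyshev's inequality then gives
$$\mu_t(\mathcal F_i^\uparrow)\ge d_i(1-2k^{-1/3}).$$
By (a) and concavity, some $i$ satisfies
$$\mu_t(\mathcal F_i^\uparrow)\le1-(1-t)^{n-1}\le(1+k^{-1/3})\big(1-(1-k/m)^{n-1}\big).$$
Finally, $(1-k/m)^{n-1}\ge\binom{m-n+1}k/\binom mk$. ∎
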